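\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[letterpaper,margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\D{\partial}
\def\eps{\epsilon}
\def\W{{\mathcal W}}
\def\Wl{{\mathcal W}_{\rm loc}}
\def\EE{{\mathcal E}}
\def\cS{{\mathcal S}}
\def\BB{{\mathcal B}}
\def\YY{{\mathcal Y}}
\def\ZZ{{\mathcal Z}}
\def\NN{{\mathcal N}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Subpolynomial growth of Sobolev norms]{Subpolynomial growth of Sobolev norms for the dispersion generalized Benjamin-Ono equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study large solutions of the dispersion generalized Benjamin-Ono equations on the line, strictly between the two integrable endpoints. These solutions are global, but the known conservation laws control only the energy norm, and solitary waves rule out scattering. We prove that every higher Sobolev norm grows at most like $\exp(C\sqrt{\log t})$, and hence more slowly than any power of $t$. The proof shows that the equation is defocusing at high frequency. Through a normal form analysis and interaction Morawetz identities, this yields energy, Strichartz and bilinear bounds at frequency $N$ on time intervals of length $\exp(c\log^2N)$.
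\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the long time behavior of real solutions to the dispersion generalized Benjamin-Ono equation on the line,
\begin{equation}\label{BO}
(\D_t-|D|^\alpha\D_x)\phi=\tfrac12\D_x(\phi^2),\qquad \phi(0)=\phi_0 .
\end{equation}
The values $\alpha=1$ and $\alpha=2$ give the Benjamin-Ono and KdV equations, which are completely integrable. Our interest is in the range $\alpha\in(1,2)$, where no integrable structure is known.

The flow conserves the mass and the energy,
\[
\int\phi^2\,dx,\qquad \int\tfrac12\big||D|^{\frac\alpha2}\phi\big|^2+\tfrac16\phi^3\,dx .
\]
By the Gagliardo-Nirenberg inequality, these bound the $H^{\alpha/2}$ norm for all time. The flow also commutes with the scaling
\begin{equation}\label{scaling}
\phi(t,x)\mapsto N^{-\alpha}\phi(N^{-1-\alpha}t,N^{-1}x),
\end{equation}
which multiplies the $L^2$ norm by $N^{\frac12-\alpha}$.

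The Cauchy problem has been studied extensively. For $\alpha\in(1,2)$, Herr-Ionescu-Kenig-Koch \cite[Theorem 1.1]{HIKK} proved that real $H^\infty$ data give unique global solutions in $C(\R;H^\infty)$, and that the solution map extends continuously from $L^2$ to $C([-T,T];L^2)$ for every $T$. These are the solutions we consider. Ai-Liu \cite{AL} lowered the threshold for local well-posedness to $s>\frac34(1-\alpha)$, removing a low frequency hypothesis of Herr \cite{Herr}. Their proof combines a normal form and a gauge transform with Strichartz and bilinear estimates at each dyadic frequency. See also \cite{MPV} for $\alpha<1$, and \cite{MZ} for unconditional uniqueness.

This theory works on the unit time scale. It leaves open how much energy can reach high frequencies over long times. At the two endpoints, infinitely many conservation laws bound all the $H^k$ norms, and for Benjamin-Ono there is now a proof of soliton resolution \cite{GGM}. For $\alpha\in(1,2)$, no conservation law above the energy is known. One cannot appeal to scattering either, since there are solitary waves of arbitrarily small mass \cite{FL}, as well as multi-solitons \cite{Ey}.

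In such a situation, iterating the local theory gives exponential bounds. Bourgain \cite{B96} and Staffilani \cite{St} showed how to obtain polynomial bounds for equations of Schr\"odinger and KdV type; see \cite{So} for later work on the line. Bourgain proved that the growth is slower than any power of $t$ for linear Schr\"odinger equations with smooth time dependent potentials \cite{B99}, and raised the corresponding question for nonlinear Hamiltonian equations \cite{B00}. The answer depends on the equation, as polynomial growth does occur for the Calogero-Moser derivative NLS on the line \cite{GL}. We are not aware of a subpolynomial bound for general large solutions of \eqref{BO} with $\alpha\in(1,2)$, or of any other non-integrable equation of KdV type with solitary waves.

Our main result is such a bound.

\begin{theorem}\label{t:main}
Let $\alpha\in(1,2)$, $s>\frac\alpha2$, and $\phi_0\in H^s(\R)$. Then the solution of \eqref{BO} satisfies
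\[
\|\phi(t)\|_{H^s}\le C\|\phi_0\|_{H^s}+C\exp\big(C\sqrt{\log(2+|t|)}\big),\qquad t\in\R,
\]
where $C$ depends only on $\alpha$, $s$, and an upper bound for $\|\phi_0\|_{H^{\alpha/2}}$. In particular, $\|\phi(t)\|_{H^s}=O(|t|^\delta)$ as $|t|\to\infty$, for every $\delta>0$.
\end{theorem}

No smallness, sign or spatial decay is assumed. The theorem follows from bounds on the Littlewood-Paley pieces $\phi_N$. These are of the same kind as the unit time bounds in \cite{AL}, but they hold for times longer than any power of $N$.

\begin{theorem}\label{t:dyadic}
In the setting of Theorem~\ref{t:main}, let $A=1+\|\phi_0\|_{H^s}^2$. There are $c=c(\alpha)>0$ and $N_0$ such that for dyadic $N\ge N_0$, on the time interval
\[
|t|\le\exp(c\log^2N),
\]
we have
\begin{enumerate}[a)]
\item the energy bound
$\ \big|\|\phi_N(t)\|_{L^2}^2-\|\phi_N(0)\|_{L^2}^2\big|\lesssim N^{\frac12-\alpha}N^{-2s}A$,
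\item the Strichartz bound
$\ \|\phi_N\|_{L^6_{t,x}}^6\lesssim N^{\alpha}N^{-2s}A$,
\item the bilinear bound
$\ \|\phi_N\,\phi_{\le N/8}\|_{L^2_{t,x}}^2\lesssim N^{-\alpha}N^{-2s}A$.
\end{enumerate}
Here $N_0$ and the implicit constants depend on the same quantities as $C$.
\end{theorem}

\begin{remark}
Some restriction on time is necessary in b), because for a solitary wave the left side is proportional to the length of the interval. We do not decide whether the $H^s$ norms are actually bounded. Our estimates for smooth solutions use only that $\alpha>1$, so they also apply when $\alpha\ge2$, for instance to the fifth order equation $\alpha=4$.
\end{remark}

The proof rests on a sign. A high frequency wave packet generates a mean flow and a second harmonic. These act back on the packet as a cubic Schr\"odinger nonlinearity, with coefficient proportional to
\begin{equation}\label{g}
g=\frac1{\alpha+1}-\frac1{2^{\alpha+1}-2}.
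\end{equation}
This is positive, which is the defocusing sign, precisely when $\alpha>1$. The same threshold appears in the spectral stability of small periodic waves \cite{Jo}.

To exploit the sign, we use the method developed by Ifrim-Tataru \cite{IT1,IT4} for small solutions of cubic defocusing equations. From their work we take the use of corrected density-flux identities, the division of quartic symbols near the resonant set, and the extraction of an $L^6$ bound from an interaction Morawetz identity. Earlier sources for these ideas are the correction terms of \cite{CKSTT,HITW} and the bilinear virial identities of \cite{CGT,PV}.

Their argument does not apply directly, for two reasons. First, \eqref{BO} is quadratic, and the normal form which would make it cubic is singular at zero frequency. We deal with this by correcting the densities rather than the solution, so that no gauge transform is needed. Second, the low frequencies need not disperse, and they can drive the high frequencies forever. Hence a global bootstrap argument cannot close. We replace it by a recursion in frequency: the norms at frequencies above $N$ are bounded by the data, plus $N^{-1/8}$ times the same norms at frequencies above $\lambda N$, for a fixed $\lambda<1$. The length of the time interval enters only at the bottom of the recursion. After about $\log N$ steps, it has been multiplied by $\exp(-c\log^2N)$.

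Section~\ref{s:multi} contains the multilinear estimates, and Section~\ref{s:nf} the normal form analysis. In Section~\ref{s:unit} we prove the energy, Strichartz and bilinear estimates at unit frequency. We rescale and iterate them in Section~\ref{s:long}.

\section{Multilinear estimates}\label{s:multi}

We work with $u=-\phi/2$, which solves
\begin{equation}\label{eq}
\D_tu=i\omega(D)u-\D_x(u^2),\qquad\omega(\xi)=\xi|\xi|^\alpha .
\end{equation}
In Sections~\ref{s:multi}--\ref{s:unit} we fix $\alpha>1$, $s>\alpha/2$, and a real solution $u\in C([0,T];H^\infty)$ with
\begin{equation}\label{small}
\|u\|_{L^\infty_tH^{\alpha/2}}\le\eps\le1 .
\end{equation}
In particular $\|u\|_{L^\infty}\lesssim\eps$. Space-time norms and integrals are over $[0,T]\times\R$. No constant depends on $T$, $\eps$ or $u$.

\subsection{Symbols}
For $\xi\in\R^k$, we write
\[
\Sigma=\xi_1+\dots+\xi_k,\qquad\Omega=\omega(\xi_1)+\dots+\omega(\xi_k),
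\]
and
\[
L_k(m)=\int m(\xi)e^{ix\Sigma}\,\hat u(\xi_1)\cdots\hat u(\xi_k)\,d\xi,
\]
normalized so that $L_k(1)=u^k$. The form $L_k(m)$ depends only on the symmetrization $\Sym m$, and its integral in $x$ depends only on the values of $m$ on $\{\Sigma=0\}$.

Let $\W$ be the algebra of symbols $m(\xi)=\int e^{iy\cdot\xi}d\mu(y)$ with $\mu$ a finite measure, normed by the total variation of $\mu$. With $T_yu=u(\cdot+y)$, we then have
\begin{equation}\label{rep}
L_k(m)=\int T_{y_1}u\cdots T_{y_k}u\,d\mu(y).
\end{equation}
Affine substitutions do not increase the $\W$ norm. We write $\Wl$ for the symbols which agree locally with elements of $\W$, and $\Wl^1$ for the $C^1$ symbols with gradient in $\Wl$. We use three standard facts.

\begin{enumerate}[(W1)]
\item For $\gamma>0$, the functions $|\xi|^\gamma$ and $\sgn(\xi)|\xi|^\gamma$ lie in $\Wl(\R)$. Since $\alpha>1$, it follows that $|\xi|^\alpha\in\Wl^1$.
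\item By Wiener's lemma, $\Wl$ and $\Wl^1$ are closed under division by nonvanishing elements.
\item If $m\in\Wl^1$ vanishes on an affine subspace $\{\ell_1=\dots=\ell_n=0\}$, then locally $m=\sum\ell_jm_j$ with $m_j\in\Wl$. If $m$ is smooth, so are the $m_j$. This is Taylor's formula with integral remainder.
\end{enumerate}

\subsection{Control parameters}
Fix a smooth even function $0\le\varphi\le1$, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Let $\psi(\xi)=\varphi(\xi)-\varphi(2\xi)$. For $M\in2^{\mathbb Z}$, set $u_M=\psi(D/M)u$, $u_{\le M}=\varphi(D/M)u$, and
\begin{align*}
E_M&=\|u_M\|_{L^\infty_tL^2_x}^2,\qquad S_M=M^{-\alpha}\|u_M\|_{L^6_{t,x}}^6,\\
B_M&=M^{\alpha-4}\sup_y\|\D_x^2u_M\cdot T_yu_{\le4M}-u_M\cdot T_y\D_x^2u_{\le4M}\|_{L^2_{t,x}}^2 .
\end{align*}
The bilinear form in $B_M$ carries the factor $\xi_1^2-\xi_2^2$, which vanishes when the two group velocities agree. Our control parameters are
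\[
\EE(N)=\sup_{M\ge N}M^{2s}E_M,\qquad\cS(N)=\sup_{M\ge N}M^{2s}S_M,\qquad\BB(N)=\sup_{M\ge N}M^{2s}B_M,
\]
and $\YY(N)=\cS(N)+\BB(N)$. They are finite because $u$ is smooth and $T<\infty$.

Until Section~\ref{s:long}, we abbreviate $\EE=\EE(\lambda)$, and likewise for $\cS,\BB,\YY$. Here $\lambda<1$ is a dyadic constant. Only finitely many symbols will occur, up to translation factors $e^{iy\cdot\xi}$, and they depend on $\alpha$ alone. We take $\lambda=\lambda(\alpha)$ small enough for all of them. Implicit constants may depend on these symbols and on $s$.

For $m\in\W$ and $k\ge2$, formula \eqref{rep} gives $\|L_k(m)\|_{L^\infty_tL^1_x}\lesssim\eps^k$. If at each point of the support of $m$ two of the frequencies exceed a fixed positive constant in modulus, then we split each input into $u_{\le\lambda}$ and $u-u_{\le\lambda}$ to obtain
\begin{equation}\label{fixedtime}
\|L_k(m)\|_{L^\infty_tL^1_x}\lesssim\eps^{k-2}\EE .
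\end{equation}

\subsection{Space-time bounds}
Let $(p_1,p_2)\neq0$, and let $\psi_j$ be bump functions supported close to $p_j$. For $M\gtrsim1$ and all $y\in\R^2$, we have
\begin{equation}\label{pair}
\big\|L_2\big(e^{iy\cdot\xi}\,b(\xi/M)\,\psi_1(\xi_1/M)\psi_2(\xi_2/M)\big)\big\|_{L^2_{t,x}}^2\lesssim M^{-\alpha-2s}\BB,
\end{equation}
where
\[
b=1\ \text{ if }|p_1|\ne|p_2|,\qquad b=|\xi_1|-|\xi_2|\ \text{ if }|p_1|=|p_2| .
\]
Indeed, say $|p_1|\ge|p_2|$. In both cases $b/(\xi_1^2-\xi_2^2)$ is smooth near $(p_1,p_2)$. So the symbol is a finite sum of bounded $\W$ multiples of the normalized symbols that define $B_{M'}$, with $M'\approx M$.

\begin{lemma}\label{l:local}
Let $k\ge4$ and $p\in\R^k\setminus\{0\}$ with $\Sigma(p)=0$. Let $n$ be the largest number of coordinates of $p$ with a common modulus. There is a neighborhood $U$ of $p$ such that for $M\gtrsim1$ and $m\in\W$ supported in $MU$,
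\[
\|L_k(m)\|_{L^1_{t,x}}\lesssim\|m\|_{\W}\cdot
\begin{cases}
\eps^{k-4}M^{-\alpha-2s}\BB,& n\le k-2,\\
\eps^{k-5}M^{-2s}(\cS\BB)^{\frac12},& n=k-1\ge4,\\
\eps^{k-6}M^{\alpha-2s}\cS,& n=k\ge6 .
\end{cases}
\]
These cases are exhaustive when $k\geq5$.
\end{lemma}

\begin{proof}
Localize the $j$th input near $Mp_j$, and use \eqref{rep} and H\"older's inequality. If $n\le k-2$, there are two disjoint pairs of coordinates with distinct moduli, and we apply \eqref{pair} to both. If $n\ge k-1$, the common modulus is nonzero, since $p\ne0$ and $\Sigma(p)=0$. For $n=k-1$, we apply \eqref{pair} to one pair and put three other inputs in $L^6$. For $n=k$, which forces $k$ to be even, we put six inputs in $L^6$. All remaining inputs go in $L^\infty$.
\end{proof}

For $k\geq5$, the lemma gains a factor of $\eps$ except on two sets. Let $\Gamma_5\subset\R^5$ consist of the nonzero points of $\{\Sigma=0\}$ with four equal moduli. Let $\Gamma_6\subset\R^6$ consist of the nonzero points of $\{\Sigma=0\}$ with six equal moduli. Each is a finite union of disjoint rays.

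\begin{lemma}\label{l:global}
Let $m\in\W(\R^k)$ vanish near the origin.
\begin{enumerate}[a)]
\item If $k\ge5$ and $\tau>0$ is small enough, then
\[
\|L_k(\varphi(\Sigma/\tau)m)\|_{L^1_{t,x}}\lesssim\eps\YY+(\cS\YY)^{\frac12}.
\]
The last term may be omitted if $k\ge7$. The same bounds hold for $|\iint L_k(m)|$.
\item Let $k=4$, and let $\Sigma$ and $\min|\xi_j|$ be bounded on the support of $m$. Then the part of $m$ outside a sufficiently large ball, smoothly cut off, gives a form with $L^1_{t,x}$ norm $O(\BB)$.
\item Let $k\in\{5,6\}$, and let the second smallest $|\xi_j|$ be bounded on the support of $m$. If $m$ is in $\Wl^1$ near $\Gamma_k$ and vanishes on $\Gamma_k$, then
\[
\Big|\iint L_k(m)\Big|\lesssim\eps\YY .
\]
\end{enumerate}
These bounds hold uniformly when $m$ is multiplied by $e^{iy\cdot\xi}$, $y\in\R^k$.
\end{lemma}

\begin{proof}
Decompose $m$ dyadically into pieces with $|\xi|\approx M\gtrsim1$, and rescale each piece to the unit annulus.

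a) Finitely many neighborhoods from Lemma~\ref{l:local} cover the part of the annulus in $\{\Sigma=0\}$. For small $\tau$, they cover all the rescaled supports. We use a partition of unity and sum in $M$, which is possible since $2s>\alpha$. The factor $\varphi(\Sigma/\tau)$ does not change the integral.

b) For large $M$, the rescaled supports lie close to the points of $\{\Sigma=0\}$ with a zero coordinate. All such points have $n\le2$.

c) Insert $\varphi(\Sigma/\tau)$. For large $M$, the rescaled supports lie close to points with two zero coordinates. These have $n\le k-2$, so the large $M$ contribute $O(\eps\BB)$. What remains has compact support, and Lemma~\ref{l:local} gains a factor of $\eps$ away from $\Gamma_k$. Near a point of $\Gamma_k$, (W3) gives
\[
m=\Sigma\,m_0+\sum(|\xi_i|-|\xi_j|)\,m_{ij},
\]
where $i,j$ range over the coordinates with the common modulus. The first term integrates to zero. In the others, we apply \eqref{pair} to the inputs $i,j$. If $k=5$, the three remaining inputs contain a pair with distinct moduli, and we use \eqref{pair} again. If $k=6$, we put three inputs in $L^6$. In both cases one input is left over, and its $L^\infty$ norm supplies the factor $\eps$.
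\end{proof}

\section{Normal form analysis}\label{s:nf}

In this section we correct quadratic densities so that they satisfy local conservation laws, up to errors in $L^1_{t,x}$. For symmetric $m$, equation \eqref{eq} gives
\[
\D_xL_k(m)=iL_k(\Sigma m),\qquad\D_tL_k(m)=iL_k(\Omega m)-iL_{k+1}(\NN m),
\]
where
\[
\NN m=k\Sym\big[(\xi_1+\xi_2)\,m(\xi_1+\xi_2,\xi_3,\dots,\xi_{k+1})\big].
\]
A quadratic density with symbol $d_2$ therefore has the linear flux $f_2=vd_2$, where
\[
v(\xi_1,\xi_2)=\frac{\omega(\xi_1)+\omega(\xi_2)}{\xi_1+\xi_2}=\int_0^1\omega'(h\xi_1-(1-h)\xi_2)\,dh .
\]
The symbol $v$ lies in $\Wl^1$, is smooth where $\xi_1\xi_2\ne0$, and satisfies $v(\xi,-\xi)=\omega'(\xi)$.

\subsection{Interactions away from zero frequency}
We have
\[
\omega(\xi_1)+\omega(\xi_2)-\omega(\xi_1+\xi_2)=(\xi_1+\xi_2)\big(v(\xi_1,\xi_2)-|\xi_1+\xi_2|^\alpha\big).
\]
As $\omega$ is odd and strictly convex on $(0,\infty)$, the left side vanishes only if $\xi_1\xi_2(\xi_1+\xi_2)=0$. Hence the last factor is nonzero whenever $\xi_1\xi_2\ne0$, and we can define
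\[
\pi=(1-\varphi(100\xi_1))(1-\varphi(100\xi_2)),\qquad\beta=\frac{\pi}{v-|\xi_1+\xi_2|^\alpha}\in\Wl^1 .
\]
By homogeneity, the part of $\beta$ where $|\xi_1|\approx|\xi_2|\approx M\gg1$ has $\W$ norm $O(M^{-\alpha})$. Since $\alpha>1$, summation gives
\begin{equation}\label{betaW}
\chi(\xi_1+\xi_2)\beta\in\W,\qquad\xi_1\chi(\xi_1+\xi_2)\beta\in\W\qquad\text{for }\chi\in C_c^\infty .
\end{equation}

Substituting $u+L_2(\beta)$ for $u$ in the density with symbol $d_2$ produces the symbols
\[
d_3^h=2\Sym[\beta(\xi_1,\xi_2)d_2(\xi_1+\xi_2,\xi_3)],\quad
d_4^h=\Sym[\beta(\xi_1,\xi_2)\beta(\xi_3,\xi_4)d_2(\xi_1+\xi_2,\xi_3+\xi_4)].
\]
We define $f_3^h$ and $f_4^h$ from $f_2$ in the same way. Then
\begin{equation}\label{hid}
\begin{aligned}
\Omega d_3^h-\Sigma f_3^h&=2\Sym[\pi(\xi_1,\xi_2)(\xi_1+\xi_2)d_2(\xi_1+\xi_2,\xi_3)],\\
\Omega d_4^h-\Sigma f_4^h&=2\Sym[\beta(\xi_1,\xi_2)\pi(\xi_3,\xi_4)(\xi_3+\xi_4)d_2(\xi_1+\xi_2,\xi_3+\xi_4)].
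\end{aligned}
\end{equation}

\subsection{Density-flux identities}
Let $\Delta\subset\R^4$ consist of the permutations of $(\xi,-\xi,\xi,-\xi)$ with $\xi>0$. Near such a point, we use the small variables
\[
\eta=\xi_1+\xi_2,\quad\eta'=\xi_3+\xi_4,\quad\theta=\xi_1+\xi_4,\quad\theta'=\xi_2+\xi_3,
\]
for which $\eta+\eta'=\theta+\theta'=\Sigma$. On $\{\Sigma=0\}$, we have there
\begin{equation}\label{q}
\Omega=\eta\theta q,\qquad q=\int_0^1\!\!\int_0^1\omega''(\xi_1-h\eta-h'\theta)\,dh\,dh'>0 .
\end{equation}

We call $d_2$ \emph{narrow} if it is supported in $(J\times-J)\cup(-J\times J)$, for an interval $J\subset[\frac14,4]$ of length at most $10^{-3}$.

\begin{proposition}\label{p:df}
Let $d_2\in C_c^\infty(\R^2)$ be real, symmetric, even, and constant near the origin. There are symmetric symbols $d_3,d_4,f_3,f_4,f_5,r_4,r_5\in\W$ with
\begin{equation}\label{ids}
\Omega d_3-\NN d_2=\Sigma f_3,\qquad\Omega d_4-\NN d_3=\Sigma f_4+r_4,\qquad-\NN d_4=\Sigma f_5+r_5,
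\end{equation}
and with the following properties.
\begin{enumerate}[a)]
\item $\|L_4(r_4)\|_{L^1_{t,x}}+\|L_5(r_5)\|_{L^1_{t,x}}\lesssim\YY$.
\item The symbols $d_3,d_4,f_4,f_5$ vanish near the origin. So does $f_3$ if $d_2(0)=0$.
\item We have $d_3,f_3\in\Wl^1$, and $\min|\xi_j|$ is bounded on their supports. Near $\Delta$, we have $d_4,f_4\in\Wl^1$ and $r_4=O(\operatorname{dist}(\xi,\Delta)^2)$.
\item If $d_2$ is narrow, then $|\Sigma|\le\frac1{100}$ and $\max|\xi_j|\ge\frac1{20}$ on the supports of $d_k$ and $f_k$ for $k\le4$. Moreover, $d_3=d_3^h$ and $f_3=f_3^h$ where $\min|\xi_j|\ge\frac1{10}$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The cubic terms.} We set $d_3=d_3^h+d_3^l$ and $f_3=f_3^h+f_3^l$. By \eqref{hid}, we must solve
\[
\Omega d_3^l-\Sigma f_3^l=n_3:=2\Sym[(1-\pi(\xi_1,\xi_2))(\xi_1+\xi_2)d_2(\xi_1+\xi_2,\xi_3)].
\]
The symbol $n_3$ is smooth, compactly supported, symmetric and odd. We find a local solution $(d,f)$ near each point.
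\begin{itemize}
\item Near the origin, $n_3=\frac43d_2(0)\Sigma$. Take $d=0$ and $f=-\frac43d_2(0)$.
\item Near a point with $\Sigma\ne0$, take $d=0$ and $f=-n_3/\Sigma$.
\item Near a point with $\Sigma=0$ and $\xi_1\xi_2\xi_3\ne0$, take $d=n_3/\Omega$ and $f=0$.
\item The remaining points are permutations of $(\xi,-\xi,0)$ with $\xi\ne0$. A symmetric odd symbol vanishes on this line, so $n_3=\xi_3n'+\Sigma n''$ with $n',n''$ smooth. With $v=v(\xi_1,\xi_2)$, we also have $\Omega=\Sigma v-\xi_3(v-|\xi_3|^\alpha)$. Take
\[
d=-\frac{n'}{v-|\xi_3|^\alpha},\qquad f=vd-n''.
\]
\end{itemize}
We glue these with a fine partition of unity on the support of $n_3$, then symmetrize and take even parts. This gives compactly supported $d_3^l,f_3^l\in\Wl^1$. The symbol $d_3^l$ is smooth where $\xi_1\xi_2\xi_3\ne0$. Near $(\xi,-\xi,0)$, it is the sum of a smooth symbol and a $\Wl^1$ multiple of $|\xi_3|^\alpha$. This follows from the identity
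\begin{equation}\label{expand}
\frac1{v-a}=\frac1v+\frac a{v(v-a)} .
\end{equation}

\emph{The quartic terms.} We set $d_4=d_4^h+d_4^l$ and $f_4=f_4^h+f_4^l$. By \eqref{hid}, we must solve $\Omega d_4^l-\Sigma f_4^l-r_4=n_4$, where
\begin{align*}
n_4=\NN d_3^l&+4\Sym[(\xi_1+\xi_2)\beta(\xi_1+\xi_2,\xi_3)d_2(\xi_1+\xi_2+\xi_3,\xi_4)]\\
&+2\Sym[\beta(\xi_1,\xi_2)(1-\pi(\xi_3,\xi_4))(\xi_3+\xi_4)d_2(\xi_1+\xi_2,\xi_3+\xi_4)].
\end{align*}
This symbol is symmetric and odd, vanishes near the origin, and lies in $\W$ by \eqref{betaW}. Both $\Sigma$ and $\min|\xi_j|$ are bounded on its support. By Lemma~\ref{l:global} b), we may place its part outside a large ball in $-r_4$; this part vanishes near $\Delta$. For the rest we again work locally.
\begin{itemize}
\item Near a point with $\Sigma\ne0$, we divide by $\Sigma$.
\item Near a point with $\Sigma=0$ and no three equal moduli, we place the symbol in $-r_4$ and use Lemma~\ref{l:local}.
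\item Near a permutation of $(\xi,\xi,\xi,-3\xi)$ with $\xi\neq0$, we divide by $\Omega\ne0$.
\end{itemize}
We choose these neighborhoods with closures disjoint from $\Delta$. Only the points of $\Delta$ remain.

Near $(\xi,-\xi,\xi,-\xi)$, the structure of $d_3^l$, and \eqref{expand} applied to $\beta$, show that $n_4=n^0+n^1$. Here $n^0$ is smooth, and $n^1$ is a sum of $\Wl^1$ multiples of
\[
\eta|\eta|^\alpha,\qquad\eta'|\eta|^\alpha,
\]
and of the analogous expressions in which $(\eta,\eta')$ is replaced by $(\eta',\eta)$, $(\theta,\theta')$ or $(\theta',\theta)$. We write
\[
\eta|\eta|^\alpha=\Sigma|\eta|^\alpha-\eta'|\eta|^\alpha,\qquad\eta'|\eta|^\alpha=\eta\eta'\sgn(\eta)|\eta|^{\alpha-1}.
\]
Thus $n^1\in\Sigma\Wl^1+\eta\eta'\Wl+\theta\theta'\Wl$.

Being symmetric and odd, $n_4$ vanishes on the planes $\{\Sigma=\eta=0\}$ and $\{\Sigma=\theta=0\}$. The restriction of $n^0$ to $\{\Sigma=0\}$ therefore vanishes to second order where $\eta=\theta=0$. Hence
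\[
n^0=\eta^2m_1+\theta^2m_2+\eta\theta m_3+\Sigma m_4
\]
with smooth $m_j$. Now $\eta^2=\Sigma\eta-\eta\eta'$ and $\theta^2=\Sigma\theta-\theta\theta'$. By \eqref{q}, $\eta\theta-\Omega/q$ is a smooth multiple of $\Sigma$. We obtain a local solution with $d_4^l$ smooth, $f_4^l\in\Wl^1$, and
\[
r_4\in\eta\eta'\Wl+\theta\theta'\Wl .
\]
After localization, two applications of \eqref{pair} bound the corresponding form by $\BB$ in $L^1_{t,x}$. We glue the local solutions and symmetrize.

\emph{The quintic terms.} The symbol $\NN d_4$ lies in $\W$ by \eqref{betaW}, and vanishes near the origin. For small $\tau$, take
\[
r_5=-\varphi(\Sigma/\tau)\NN d_4,\qquad f_5=-\frac{1-\varphi(\Sigma/\tau)}{\Sigma}\,\NN d_4 .
\]
The last fraction is an $H^1$ function of $\Sigma$, so it lies in $\W$. Lemma~\ref{l:global} a) gives the bound for $r_5$.

This proves a)--c). For d), note that the construction enlarges the supports of $n_3$ and $n_4$ by as little as we wish, and that $\min|\xi_j|\le\frac1{50}$ on the support of $n_3$.
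\end{proof}

Define the corrected density, the flux and the source by
\[
\mathbf D=\sum_{k=2}^4L_k(d_k),\qquad\mathbf F=\sum_{k=2}^5L_k(f_k),\qquad\mathbf R=iL_4(r_4)+iL_5(r_5).
\]
Then
\begin{equation}\label{law}
\D_t\mathbf D=\D_x\mathbf F+\mathbf R,\qquad\|\mathbf R\|_{L^1_{t,x}}\lesssim\YY,\qquad\|\mathbf D\|_{L^\infty_tL^1_x}\lesssim\eps^2 .
\end{equation}
If $d_2$ is narrow, then d) and \eqref{fixedtime} also give $\|\mathbf D\|_{L^\infty_tL^1_x}\lesssim\EE$.

\subsection{The defocusing coefficient}
The next lemma uses only \eqref{ids} and properties c) and d). It therefore applies to linear combinations of the families constructed above, with a common interval $J$.

\begin{lemma}\label{l:diag}
Let $d_2$ be narrow, let $\xi\in J$, and assume that
\[
d_2(\xi+h_1,-\xi+h_2)=\tfrac a2(h_1-h_2)+O(|h|^2).
\]
Then, with $g$ as in \eqref{g},
\begin{align*}
f_3-\omega'(\xi)d_3&=0&&\text{at }(\xi,-\xi,0)\text{ and at }\pm(\xi,\xi,-2\xi),\\
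f_4-\omega'(\xi)d_4&=\tfrac23\,a\,g\,\xi^{1-\alpha}&&\text{at }(\xi,-\xi,\xi,-\xi).
\end{align*}
\end{lemma}

\begin{proof}
At $\pm(\xi,\xi,-2\xi)$, we have $d_3=d_3^h=0$ and $f_3=f_3^h=0$, because $d_2(\xi,-\xi)=d_2(2\xi,-2\xi)=0$.

At $(\xi_1,\xi_2,\xi_3)=(\xi+h_1,-\xi+h_2,h_3)$, we compute
\begin{align*}
\NN d_2&=\tfrac23\big[(\xi_1+\xi_3)d_2(\xi_1+\xi_3,\xi_2)+(\xi_2+\xi_3)d_2(\xi_1,\xi_2+\xi_3)\big]\\
&=\tfrac23a\xi h_3+O(|h|^2),
\end{align*}
while $\Omega=\omega'(\xi)(h_1+h_2)+O(|h|^2)$. Comparing linear terms in the first identity of \eqref{ids} gives
\begin{equation}\label{mean}
f_3=\omega'(\xi)d_3=-\tfrac23a\xi\qquad\text{at }(\xi,-\xi,0).
\end{equation}

Next we evaluate the second identity of \eqref{ids} at $(\xi+h,-\xi+h,\xi+h,-\xi+h)$. There $\Sigma=4h$, $\Omega=4\omega'(\xi)h+O(h^2)$, and $r_4=O(h^2)$. The symbol $\NN d_3$ is one half of the sum, over the six pairs $i<j$, of $(\xi_i+\xi_j)d_3(\xi_i+\xi_j,\cdot,\cdot)$.

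Four pairs have $\xi_i+\xi_j=2h$. By \eqref{mean}, together they contribute
\[
-\frac{8a\xi}{3\omega'(\xi)}\,h+o(h).
\]
For the other two pairs we have $d_3=d_3^h$. With
\[
\beta_0=\beta(2\xi,-\xi)=\frac{\xi^{-\alpha}}{2^{\alpha+1}-2},
\]
we find, up to $O(h^2)$,
\begin{align*}
d_3(2\xi+2h,-\xi+h,-\xi+h)&=\tfrac43\beta_0\,d_2(\xi+3h,-\xi+h)=\tfrac43\beta_0ah,\\
d_3(-2\xi+2h,\xi+h,\xi+h)&=\tfrac43\beta_0\,d_2(\xi+h,-\xi+3h)=-\tfrac43\beta_0ah .
\end{align*}
These two pairs contribute $\frac83a\xi\beta_0h+O(h^2)$. Since $\omega'(\xi)=(\alpha+1)\xi^\alpha$, we conclude that
\[
\NN d_3=-\tfrac83ag\xi^{1-\alpha}h+o(h).
\]
It remains to divide the identity by $4h$ and let $h\to0$.
\end{proof}

\section{Energy, Strichartz and bilinear estimates}\label{s:unit}

The goal of this section is the following estimate at unit frequency.

\begin{theorem}\label{t:unit}
Assume \eqref{small}. Then for $t\in[0,T]$,
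\begin{align}
\big|\|u_1(t)\|_{L^2}^2-\|u_1(0)\|_{L^2}^2\big|&\lesssim\eps\EE+\YY,\label{uE}\\
S_1&\lesssim\eps^2\EE+\eps\YY,\label{uS}\\
B_1&\lesssim\eps^2\EE+\eps\YY+(\cS\YY)^{\frac12}.\label{uB}
\end{align}
\end{theorem}

\subsection{The energy estimate}
Apply \eqref{law} with $d_2=\psi(\xi_1)\psi(\xi_2)$, so that $L_2(d_2)=u_1^2$. The integral $\int\mathbf D\,dx$ changes by $O(\YY)$. The symbols $d_3$ and $d_4$ vanish near the origin. After we insert $\varphi(\Sigma/\tau)$ with $\tau$ small, two frequencies are bounded away from zero on their supports. By \eqref{fixedtime}, they contribute $O(\eps\EE)$ to $\int\mathbf D\,dx$. This proves \eqref{uE}.

\subsection{The interaction functional}
Consider two laws of the form \eqref{law}, the first of them narrow. We differentiate
\[
\iint_{x<x'}\mathbf D(t,x)\,\mathbf D'(t,x'+y)\,dx\,dx'
\]
in time, integrate by parts, and integrate over $[0,T]$. The boundary terms are $O(\eps^2\EE)$, and the source terms are $O(\eps^2\YY)$. Hence, uniformly in $y$,
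\begin{equation}\label{mor}
\Big|\iint\mathbf F\,T_y\mathbf D'-\mathbf D\,T_y\mathbf F'\,dx\,dt\Big|\lesssim\eps^2(\EE+\YY).
\end{equation}
The integrand is a sum of forms of orders $4$ to $9$. Their symbols lie in $\W$ and vanish near the origin, since those of the narrow law do.

To treat the quartic part, we use the following consequence of (W3). If $m\in\Wl^1$, then on the cube of radius $\delta$ about a fixed point $p$,
\begin{equation}\label{freeze}
m=m(p)+\tilde m,\qquad\|\tilde m\|_{\W}\le C\delta,
\end{equation}
with $C$ independent of $\delta$. Indeed, the function $\xi\varphi(\xi/\delta)$ has $\W$ norm $O(\delta)$.

\subsection{Transversal interactions}

\begin{lemma}\label{l:trans}
Let $\xi_0\in[\frac12,2]$ and $\xi_0'\ge0$, with $\xi_0'\ne\xi_0$. There are bump functions $\chi$ and $\chi^*$, equal to $1$ near $\xi_0$ and $\xi_0'$ respectively, such that $z=\chi(D)u$ and $w=\chi^*(D)u$ satisfy
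\[
\sup_y\|z\,T_yw\|_{L^2_{t,x}}^2\lesssim\eps^2\EE+\eps\YY+(\cS\YY)^{\frac12}.
\]
\end{lemma}

\begin{proof}
Take the supports within distance $\delta$ of $\xi_0$ and $\xi_0'$. If $\xi_0'=0$, take $\chi^*$ even; otherwise take it supported away from zero. Proposition~\ref{p:df} applies to the densities $|z|^2$ and $|w|^2$, and the first is narrow. By \eqref{freeze} applied to $v$, and by \eqref{rep}, the quartic part of \eqref{mor} equals
\[
(\omega'(\xi_0)-\omega'(\xi_0'))\|z\,T_yw\|_{L^2}^2+O(\delta)\sup_{y'}\|z\,T_{y'}w\|_{L^2}^2 .
\]
The leading coefficient is nonzero. We fix $\delta$ small enough to absorb the second term, after taking the supremum in $y$. Lemma~\ref{l:global} a) bounds all terms of higher order.
\end{proof}

\subsection{Parallel interactions}
For the self-interaction at a single frequency, we cannot afford the error $(\cS\YY)^{1/2}$. We must instead use the structure of the quintic and sextic terms.

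\begin{lemma}\label{l:par}
Let $\xi_0\in[\frac12,2]$. There are bump functions $\chi$ and $\tilde\chi$, with $\chi=1$ and $\tilde\chi>0$ near $\xi_0$, such that $z=\chi(D)u$ and $\tilde z=\tilde\chi(D)u$ satisfy
\[
\sup_y\|\D_x(z\,T_y\bar z)\|_{L^2_{t,x}}^2+\|\tilde z\|_{L^6_{t,x}}^6\lesssim\eps^2\EE+\eps\YY .
\]
\end{lemma}

\begin{proof}
Let $\rho\ge0$ be a bump function supported in $J=[\xi_0-\delta,\xi_0+\delta]$ and equal to $1$ near $\xi_0$. Set
\[
\chi=\rho^3,\qquad\tilde\chi=(2g\xi^{1-\alpha})^{\frac16}\rho^2 .
\]
Here we use that $g>0$. Consider the localized mass and momentum densities, with symbols
\[
d_2^0=\Sym[\chi(\xi_1)\chi(-\xi_2)],\qquad d_2^1=p\,d_2^0,\qquad p=\tfrac12|\xi_1-\xi_2| .
\]
Both are narrow. Subtracting two instances of \eqref{mor}, we obtain
\begin{equation}\label{mor2}
\Big|\iint\mathbf F^1T_y\mathbf D^0+\mathbf D^0T_y\mathbf F^1-\mathbf D^1T_y\mathbf F^0-\mathbf F^0T_y\mathbf D^1\Big|\lesssim\eps^2(\EE+\YY).
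\end{equation}
The integrand is unchanged if we exchange the translated and untranslated factors. We sort its terms by order.

\emph{Quartic terms.} Let $\xi_1,\dots,\xi_4$ be the frequencies of $z,\bar z,T_yz,T_y\bar z$. By \eqref{q}, the symbol on $\{\Sigma=0\}$ is
\[
\big(p(\xi_1,\xi_2)-p(\xi_3,\xi_4)\big)\big(v(\xi_1,\xi_2)-v(\xi_3,\xi_4)\big)=\theta\cdot\frac\Omega\eta=-\theta\theta'q .
\]
Applying \eqref{freeze} to $q$, we see that these terms contribute
\begin{equation}\label{J4}
\omega''(\xi_0)\|\D_x(z\,T_y\bar z)\|_{L^2}^2+O(\delta)\sup_{y'}\|\D_x(z\,T_{y'}\bar z)\|_{L^2}^2 .
\end{equation}
We fix $\delta$ so that the $O(\delta)$ coefficient is at most $\omega''(\xi_0)/2$ in modulus. All constants below may depend on $\delta$.

Next consider the terms in which the untranslated factor has order $k\in\{3,4\}$ and the translated factor is quadratic. Apart from the translation, their symbol is
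\[
j_{k+2}=d_2^0(\zeta)\Big[(f_k^1-p(\zeta)f_k^0)-v(\zeta)(d_k^1-p(\zeta)d_k^0)\Big],\qquad\zeta=(\xi_{k+1},\xi_{k+2}),
\]
where $f^i_k$ and $d^i_k$ are evaluated at $(\xi_1,\dots,\xi_k)$. When $\zeta=\pm(\xi,-\xi)$ with $\xi\in J$, the bracket is $f_k-\omega'(\xi)d_k$ for the density $d_2^1-\xi d_2^0$. This density satisfies the hypothesis of Lemma~\ref{l:diag}, with $a=\frac12\chi(\xi)^2$.

\emph{Quintic terms.} Take a point of $\Gamma_5$ with $\zeta$ in the support of $d_2^0$. The first three frequencies have sum at most $2\delta$ in modulus, so they cannot share a modulus in $J$. Hence $\zeta=\pm(\xi,-\xi)$, and the first three frequencies are a permutation of $(\xi,-\xi,0)$ or of $\pm(\xi,\xi,-2\xi)$. By Lemma~\ref{l:diag}, $j_5$ vanishes there. Since $j_5\in\Wl^1$, Lemma~\ref{l:global} c) shows that its contribution is $O(\eps\YY)$.

\emph{Sextic terms.} The symbol $j_6$ is in $\Wl^1$ near $\Gamma_6$. By Lemma~\ref{l:diag}, its value at $(\xi,-\xi,\xi,-\xi,\xi,-\xi)$ is
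\[
\tfrac23\big(\tfrac12\chi(\xi)^2\big)^2g\,\xi^{1-\alpha}=\tfrac16\tilde\chi(\xi)^4\cdot\tfrac12\tilde\chi(\xi)^2 .
\]
This is also the value of the product of the symmetric symbols of $|\tilde z|^4$ and $|\tilde z|^2$. Both expressions vanish near the points of $\Gamma_6$ with $\xi_5=\xi_6$. Lemma~\ref{l:global} c) therefore applies to their difference, and $j_6$ contributes
\[
\iint|\tilde z|^4\,|T_y\tilde z|^2+O(\eps\YY).
\]

The terms with the two factors exchanged are handled in the same way. The other sextic terms are products of two cubic factors. By Proposition~\ref{p:df} d), the three frequencies in a cubic factor cannot have equal moduli. These symbols thus vanish near $\Gamma_6$. Each factor has a bounded frequency, so Lemma~\ref{l:global} c) gives $O(\eps\YY)$.

\emph{Higher order terms.} These are $O(\eps\YY)$ by Lemma~\ref{l:global} a).

Collecting the terms in \eqref{mor2}, we find that the sum of \eqref{J4} and
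\[
\iint|\tilde z|^4|T_y\tilde z|^2+|\tilde z|^2|T_y\tilde z|^4
\]
is $O(\eps^2\EE+\eps\YY)$, uniformly in $y$. Dropping this nonnegative integral and taking the supremum in $y$ gives the bilinear bound. Setting $y=0$ then gives the $L^6$ bound.
\end{proof}

\subsection{Proof of \eqref{uS} and \eqref{uB}}
Cover $[\frac12,2]$ by finitely many of the neighborhoods in Lemma~\ref{l:par}. Since $u$ is real, $u_1$ is a finite sum of $\W$ multipliers applied to the functions $\tilde z$ and their conjugates. This proves \eqref{uS}.

The symbol defining $B_1$ is a translate of $(\xi_1^2-\xi_2^2)\psi(\xi_1)\varphi(\xi_2/4)$. We decompose it by a finite partition of unity.
\begin{itemize}
\item Near a point with $|\xi_1|\ne|\xi_2|$, we use Lemma~\ref{l:trans}, conjugating a factor if its frequency is negative.
\item Near a point with $\xi_1=-\xi_2$, we use the factor $\xi_1+\xi_2$ and Lemma~\ref{l:par}.
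\item Near a point with $\xi_1=\xi_2$, we use the factor $\xi_1-\xi_2$. With $w=T_yz$, we have the pointwise identity
\[
|z_xw-zw_x|^2=|\D_x(z\bar w)|^2-\D_x|z|^2\,\D_x|w|^2,
\]
which reduces this case to Lemma~\ref{l:par} as well.
\end{itemize}
This proves \eqref{uB}, and completes the proof of Theorem~\ref{t:unit}.\qed

\section{Long time bounds}\label{s:long}

We now prove Theorems~\ref{t:main} and \ref{t:dyadic}. It suffices to consider data in $H^\infty$. Indeed, the regularized data $\varphi(D/n)\phi_0$ satisfy the same bounds as $\phi_0$, and by \cite{HIKK} the corresponding solutions converge in $C([-T,T];L^2)$. All our conclusions pass to this limit. By the symmetry $(t,x)\mapsto(-t,-x)$, it also suffices to consider positive times.

Let $u$ then be a smooth solution of \eqref{eq} on $[0,T]$, of arbitrary size. The conservation laws give $\|u\|_{L^\infty_tH^{\alpha/2}}\le K$, with $K$ depending only on $\alpha$ and the bound for $\|\phi_0\|_{H^{\alpha/2}}$. From now on, implicit constants may depend on $K$.

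\subsection{The recursion}
Write $\nu=\nu_N=N^{\frac12-\alpha}$. For large dyadic $N$, the solution rescaled by \eqref{scaling} satisfies \eqref{small} with $\eps=K\nu$. Its parameters $E_M$, $S_M$, $B_M$ equal
\[
\nu^2E_{NM},\qquad\nu^4S_{NM},\qquad\nu^4B_{NM},
\]
in terms of those of $u$. Theorem~\ref{t:unit} therefore gives
\begin{align}
N^{2s}\big|\|u_N(t)\|_{L^2}^2-\|u_N(0)\|_{L^2}^2\big|&\lesssim\nu\EE(\lambda N)+\nu^2\YY(\lambda N),\label{rE}\\
\cS(N)&\lesssim\EE(\lambda N)+\nu\YY(\lambda N),\label{rS}\\
\BB(N)&\lesssim\EE(\lambda N)+\nu\YY(\lambda N)+\big(\cS(\lambda N)\YY(\lambda N)\big)^{\frac12}.\label{rB}
\end{align}
In the last two lines we have taken the supremum over the frequencies $M\ge N$. This is allowed because the right sides are nonincreasing in $N$.

Define the nonincreasing function
\[
\ZZ(N)=\EE(N)+\nu_N^{\frac12}\cS(N)+\nu_N\BB(N).
\]

\begin{proposition}\label{p:rec}
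There is $c=c(\alpha)>0$ such that for all sufficiently large $N$,
\[
\ZZ(N)\lesssim A+T\exp(-4c\log^2N).
\]
\end{proposition}

\begin{proof}
We have $\cS(\lambda N)\le\nu^{-1/2}\ZZ(\lambda N)$ and $\YY(\lambda N)\le\nu^{-1}\ZZ(\lambda N)$. Inserting these in \eqref{rE}--\eqref{rB} yields
\[
\EE(N)\lesssim A+\nu\ZZ(\lambda N),\qquad\nu^{\frac12}\cS(N)+\nu\BB(N)\lesssim\nu^{\frac14}\ZZ(\lambda N).
\]
Note that $\nu^{1/4}\le N^{-1/8}$. Hence there are constants $C_1$ and $N_*$, independent of $T$ and $A$, such that
\begin{equation}\label{rec}
\ZZ(N)\le C_1A+N^{-\frac1{16}}\ZZ(\lambda N),\qquad N\ge N_* .
\end{equation}
We enlarge $N_*$ so that $N_*^{-1/16}\lambda^{\frac12-\alpha}\le\frac12$.

For the finitely many frequencies $\lambda N_*\le M<N_*$, Bernstein's inequality gives $E_M\lesssim1$ and $S_M+B_M\lesssim T$. Thus
\[
\ZZ(\lambda N_*)\le\lambda^{\frac12-\alpha}\ZZ(N_*)+C(1+T).
\]
Since $\ZZ(N_*)$ is finite, \eqref{rec} at $N=N_*$ implies $\ZZ(N_*)\lesssim A+T$. This is the only place where the length of the time interval enters.

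At $N=\lambda^{-n}N_*$, the factor $N^{-1/16}$ in \eqref{rec} is at most $\frac12\lambda^{n/16}$. By induction,
\[
\ZZ(\lambda^{-n}N_*)\le2C_1A+\lambda^{n(n+1)/32}\ZZ(N_*).
\]
For large $N$, we can choose $n\ge\log N/(4\log\lambda^{-1})$ with $\lambda^{-n}N_*\le N$. As $\ZZ$ is nonincreasing, the proposition follows with $4c=1/(512\log\lambda^{-1})$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:dyadic}}
Let $N$ be large and $T=\exp(c\log^2N)$. By Proposition~\ref{p:rec}, we have $\ZZ(M)\lesssim A$ for all $M\ge\sqrt N$. Part a) now follows from \eqref{rE}. By \eqref{rS}, we also have $\cS(M)\lesssim A$ for $M\ge\lambda^{-1}\sqrt N$, which contains part b).

For c), inequality \eqref{rB} becomes
\[
\frac{\YY(M)}A\le C+C\Big(\frac{\YY(\lambda M)}A\Big)^{\frac12},\qquad M\ge\lambda^{-2}\sqrt N .
\]
At the bottom of this range, $\YY/A\lesssim N^\alpha$. After $O(\log\log N)$ iterations, the bound is reduced to a constant. There is room for a multiple of $\log N$ iterations below frequency $N$, so $\BB(N)\lesssim A$. Finally, $|\xi_1^2-\xi_2^2|\approx N^2$ on the frequency support of the inputs of $u_Nu_{\le N/8}$. Dividing the symbol by this factor gives $\|u_Nu_{\le N/8}\|_{L^2}^2\lesssim N^{-\alpha}B_N$, which proves c).\qed

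\subsection{Proof of Theorem~\ref{t:main}}
Given $t$, let $N_t$ be the least dyadic number with $N_t\ge N_0$ and $\exp(c\log^2N_t)\ge|t|$. Then
\[
N_t\lesssim\exp\sqrt{c^{-1}\log(2+|t|)} .
\]
We use the conservation laws below frequency $N_t$, and Theorem~\ref{t:dyadic} a) above it:
\begin{align*}
\|\phi(t)\|_{H^s}^2&\lesssim N_t^{2s-\alpha}K^2+\sum_{N\ge N_t}\Big(N^{2s}\|\phi_N(0)\|_{L^2}^2+N^{\frac12-\alpha}A\Big)\\
&\lesssim N_t^{2s-\alpha}+\|\phi_0\|_{H^s}^2 .
\end{align*}
This is the stated bound.\qed

\begin{thebibliography}{99}

\bibitem{AL} A. Ai and G. Liu. The dispersion generalized Benjamin-Ono equation. arXiv:2407.01472, 2024.

\bibitem{B96} J. Bourgain. On the growth in time of higher Sobolev norms of smooth solutions of Hamiltonian PDE. \emph{Internat. Math. Res. Notices}, (6):277--304, 1996.

\bibitem{B99} J. Bourgain. On growth of Sobolev norms in linear Schr\"odinger equations with smooth time dependent potential. \emph{J. Anal. Math.}, 77:315--348, 1999.

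\bibitem{B00} J. Bourgain. Problems in Hamiltonian PDE's. \emph{Geom. Funct. Anal.}, Special Volume, Part I:32--56, 2000.

\bibitem{CGT} J. Colliander, M. Grillakis, and N. Tzirakis. Tensor products and correlation estimates with applications to nonlinear Schr\"odinger equations. \emph{Comm. Pure Appl. Math.}, 62:920--968, 2009.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, and T. Tao. Sharp global well-posedness for KdV and modified KdV on $\R$ and $\mathbb T$. \emph{J. Amer. Math. Soc.}, 16:705--749, 2003.

\bibitem{Ey} A. Eychenne. Asymptotic $N$-soliton-like solutions of the fractional Korteweg-de Vries equation. \emph{Rev. Mat. Iberoam.}, 39:1813--1862, 2023.

\bibitem{FL} R. L. Frank and E. Lenzmann. Uniqueness of non-linear ground states for fractional Laplacians in $\R$. \emph{Acta Math.}, 210:261--318, 2013.

\bibitem{GGM} L. Gassot, P. G\'erard, and P. D. Miller. A proof of the soliton resolution conjecture for the Benjamin-Ono equation. arXiv:2601.10488, 2026.

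\bibitem{GL} P. G\'erard and E. Lenzmann. The Calogero-Moser derivative nonlinear Schr\"odinger equation. \emph{Comm. Pure Appl. Math.}, 77:4008--4062, 2024.

\bibitem{Herr} S. Herr. Well-posedness for equations of Benjamin-Ono type. \emph{Illinois J. Math.}, 51:951--976, 2007.

\bibitem{HIKK} S. Herr, A. D. Ionescu, C. E. Kenig, and H. Koch. A para-differential renormalization technique for nonlinear dispersive equations. \emph{Comm. Partial Differential Equations}, 35:1827--1875, 2010.

\bibitem{HITW} J. K. Hunter, M. Ifrim, D. Tataru, and T. K. Wong. Long time solutions for a Burgers-Hilbert equation via a modified energy method. \emph{Proc. Amer. Math. Soc.}, 143:3407--3412, 2015.

\bibitem{IT1} M. Ifrim and D. Tataru. Global solutions for 1D cubic defocusing dispersive equations: Part I. \emph{Forum Math. Pi}, 11:e31, 2023.

\bibitem{IT4} M. Ifrim and D. Tataru. Global solutions for 1D cubic defocusing dispersive equations, Part IV: general dispersion relations. Preprint, 2025.

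\bibitem{Jo} M. A. Johnson. Stability of small periodic waves in fractional KdV-type equations. \emph{SIAM J. Math. Anal.}, 45:3168--3193, 2013.

\bibitem{MPV} L. Molinet, D. Pilod, and S. Vento. On well-posedness for some dispersive perturbations of Burgers' equation. \emph{Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire}, 35:1719--1756, 2018.

\bibitem{MZ} L. Molinet and W. Zhu. $L^2(\R)$-unconditional well-posedness for low dispersion fractional KdV equations. arXiv:2604.20405, 2026.

\bibitem{PV} F. Planchon and L. Vega. Bilinear virial identities and applications. \emph{Ann. Sci. \'Ec. Norm. Sup\'er. (4)}, 42:261--290, 2009.

\bibitem{So} V. Sohinger. Bounds on the growth of high Sobolev norms of solutions to nonlinear Schr\"odinger equations on $\R$. \emph{Indiana Univ. Math. J.}, 60:1487--1516, 2011.

\bibitem{St} G. Staffilani. On the growth of high Sobolev norms of solutions for KdV and Schr\"odinger equations. \emph{Duke Math. J.}, 86:109--142, 1997.

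\end{thebibliography}

\end{document}
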